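\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\sP}{\mathcal{P}}
\newcommand{\sK}{\mathcal{K}}
\newcommand{\ra}{\rightarrow}
\newcommand{\Proof}{{\it Proof. }}
\newcommand{\QED}{\hspace*{\fill}$Q.E.D.$\medskip}
\newtheorem{teo}{Theorem}[section]
\newtheorem{df}[teo]{Definition}
\newtheorem{lem}[teo]{Lemma}
\newtheorem{oss}[teo]{Remark}
\newtheorem{prop}[teo]{Proposition}

\begin{document}

\title{Real hypersurfaces are not quasi-simple}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the rigid isotopy class of a nonsingular real hypersurface $Y\subset\PP^n$ is not determined by the topology of the pair $(\C\PP^n,Y)$ together with complex conjugation. For each $n\geq2$ we construct arbitrarily many hypersurfaces which are equivariantly isotopic and pairwise not rigidly isotopic. The isotopies are smooth for $n\geq4$, and topological for plane curves and for surfaces in $\PP^3$.
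\end{abstract}

\maketitle

\section{Introduction}

A real manifold is a compact complex manifold $X$ with an antiholomorphic involution $\sigma$. Deforming the pair $(X,\sigma)$ does not change its differentiable type, and one would like to know to what extent the converse holds.

\begin{df}
A deformation class of complex manifolds is {\bf quasi-simple} if any two real manifolds in it which are equivariantly diffeomorphic are deformation equivalent as real manifolds. The same definition applies when $\sigma$ is replaced by a finite group of holomorphic and antiholomorphic automorphisms.
\end{df}

Catanese and Frediani \cite{cf} ask which real manifolds have this property, and establish it for certain three-dimensional torus bundles over tori. It holds for curves and for many special surfaces (see \cite{dk}, \cite{kh}, \cite{we}). Kharlamov and Kulikov \cite{kk} showed that it fails for Campedelli surfaces.

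The oldest case of the problem is that of hypersurfaces, which belongs to Hilbert's sixteenth problem. Two nonsingular real hypersurfaces of $\PP^n$ are {\bf rigidly isotopic} if they are joined by a path of nonsingular real hypersurfaces of the same degree. They are {\bf equivariantly isotopic} if an isotopy of $\C\PP^n$ commuting with complex conjugation carries one to the other. The first relation implies the second.

\medskip
QUESTION: are equivariantly isotopic real hypersurfaces rigidly isotopic, at least up to a real projective transformation?
\medskip

The answer is positive for plane curves of degree at most six and for quartic surfaces (Rokhlin \cite{ro}, Nikulin \cite{ni}), and for cubic fourfolds (Finashin and Kharlamov \cite{fk}). Marin \cite{ma} and Fiedler \cite{fi} found curves of degree seven which have the same arrangement of ovals and the same complex orientations but are not rigidly isotopic. These data, however, are only a part of the equivariant topology of the pair. We know of no earlier negative answer to the question, for any $n$.

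We show that the answer is negative for every $n\geq 2$.

\medskip
{\bf Theorem A } {\em Let $n\geq2$ and $k\geq1$. For every sufficiently large $d$ there are nonsingular real hypersurfaces $Y_1,\dots,Y_k\subset\PP^n$ of degree $d$ such that

i) no two of them are rigidly isotopic, even after a real projective transformation;

ii) any two of them are equivariantly isotopic, by diffeomorphisms if $n\geq4$ and by homeomorphisms if $n=2,3$.}
\medskip

In particular, no topological invariant of a real plane curve, its embedding in $\C\PP^2$ and the conjugation can classify such curves up to rigid isotopy. We do not know whether the isotopies can be made smooth for $n=2,3$ (see Remark \ref{low}).

The main tool says that, locally and stably, the real part determines the whole equivariant topology. The terms are defined in section 2.

\medskip
{\bf Theorem B } {\em Let $g,g'$ be real polynomials with nonsingular zero sets and with leading part $x_1^{a_1}+\dots+x_n^{a_n}$, where the $a_j$ are even. Assume that their real zero sets are isotopic in $\R^n$. Then their complex zero sets become equivariantly isotopic, relative to infinity, after finitely many conjugate pairs of middle-dimensional embedded surgeries.}
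\medskip

Passing to double coverings gives the following statement about abstract real manifolds.

\medskip
{\bf Theorem C } {\em Let $n\geq4$ and $k\geq 1$. There are $k$ simply connected real projective $n$-folds with $b_2=1$, all double coverings of $\PP^n$, which are deformation equivalent as complex manifolds and equivariantly diffeomorphic, and no two of which are joined by a real deformation through K\"ahler manifolds.

They are also equivariantly diffeomorphic for the group $(\Z/2)^2$ generated by the real structure and the covering involution. No two of these actions are joined by any equivariant deformation, K\"ahler or not.}
\medskip

Let us describe the method and its sources. The obstruction to rigid isotopy is B\'ezout's theorem for the lines through a deep nest, as in \cite{ma} and \cite{fi}. This obstruction disappears when the degree is raised, because every isotopy of real parts then becomes algebraic (cf. \cite{na}). To prove Theorem B we raise the degree in a ball, and return to the original boundary by attaching the mirror image of the part that was added. The net effect is a set of surgeries. We then arrange that these surgeries are trivial, and that the hypersurface already contains enough trivial handles elsewhere to supply them.

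The scheme of stabilizing and then cancelling is modelled on Kreck's \cite{kr}; for stable isotopy of surfaces see \cite{bs}. That complex hypersurfaces contain superfluous handles is due to Freedman \cite{fr} in high dimensions, and to Rudolph \cite{ru} for curves in the topological category. The Seifert form computation in Lemma \ref{absorb} is of the kind used in \cite{bfll}.

The paper is organized as follows. Section 2 collects standard facts on Milnor fibres and embedded surgery. In section 3 we prove Theorem B and construct polynomials for which all surgeries are trivial. Section 4 locates the trivial handles. Section 5 contains the construction of the hypersurfaces and the proofs of Theorems A and C.

\section{Milnor pairs and surgeries: generalities}

Throughout the paper $n\geq2$ and $m:=n-1$. Isotopies are ambient, fix a neighbourhood of the boundary if there is one, and are smooth unless we say otherwise. Except in Lemma \ref{absorb}, they commute with complex conjugation.

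\begin{df}
Let $a=(a_1,\dots,a_n)$ be positive even integers, and give $x_j$ the weight $1/a_j$. We denote by $\sP(a)$ the convex set of the real polynomials
$$g=c_1x_1^{a_1}+\dots+c_nx_n^{a_n}+(\text{terms of weight}<1),\qquad c_j>0 .$$
We set $M_g:=\{g=0\}\subset\C^n$ and $F_g:=M_g\cap\R^n$. We call $g$ nonsingular if $0$ is a regular value of $g$ on $\C^n$.
\end{df}

Under weighted dilations $g$ tends to its leading part, which has an isolated critical point and is positive on $\R^n\setminus0$. This gives the first two of the following standard facts (cf. \cite{mi}, \cite{agv}). They hold uniformly for $g$ in a compact convex set $\sK\subset\sP(a)$. We write $x=(x_1,x')$.

\medskip
(F1) Outside a large weighted ball $B$, the hypersurface $M_g$ is nonsingular and has no real points, and the pair $(\C^n,M_g)$ is the product of $(\partial B,M_g\cap\partial B)$ with a half line. These boundary pairs form a trivial family over $\sK$. We fix a trivialization, so that all the $M_g\cap B$ have the same boundary. We call $(B,M_g\cap B)$ the {\bf Milnor pair} of $g$, and denote it again by $M_g$. A path of nonsingular polynomials gives an isotopy of Milnor pairs.

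In place of $B$ one may use $D_\rho\times B'$ with rounded corners. Here $D_\rho=\{|x_1|\leq\rho\}$ is a large disc, and $B'$ is a weighted ball in the variables $x'$ which is large with respect to $\rho$. The two choices are identified by the flow of a vector field tangent to $M_g$ and close to the weighted Euler field.

\medskip
(F2) Over a compact subset of the $x_1$-plane, the fibres of $x_1|_{M_g}$ are transversal to all large weighted spheres in the variables $x'$. Hence the pair $(\C^n,M_g)$ is locally trivial over the $x_1$-plane, away from the finitely many critical values of $x_1|_{M_g}$. For general $g$ the critical points are nondegenerate. When a domain in the $x_1$-plane grows across a critical value, each critical point adds an $m$-handle to the part of $M_g$ over the domain, and an $(m+1)$-cell to its complement.

\medskip
(F3) By biduality, a general point of the discriminant hypersurface has exactly one singular point (\cite{gkz}, Chapter 1). A real polynomial with a nonreal singular point has at least two. Therefore a general path in $\sP(a)$, or in the space of real forms of given degree, meets no polynomial with a nonreal singular point.

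\begin{lem}\label{conn}
Let $g\in\sP(a)$ be nonsingular. Then $M_g$ is $(m-1)$-connected, $\pi_1(\C^n\setminus M_g)\cong\Z$ is generated by a meridian, and $\pi_i(\C^n\setminus M_g)=0$ for $2\leq i\leq m$.
\end{lem}

\Proof We may assume that the critical points of $g$ are nondegenerate. Up to homotopy, $\C^n$ is obtained from $M_g$ by attaching $n$-cells, the Lefschetz thimbles. This gives the first assertion. The covering of $\C^n\setminus M_g$ on which $\log g$ is defined is also obtained from $M_g$ by attaching $n$-cells, and these include a complete set of thimbles. So it is obtained from a contractible space by attaching $n$-cells, and it is $m$-connected. \QED

\begin{df}
Let $M$ be an oriented submanifold of dimension $2m$ in a manifold of dimension $2m+2$. Take an embedded handle $D^m\times D^{m+1}$ which meets $M$ exactly in $S^{m-1}\times D^{m+1}$. The corresponding {\bf surgery} replaces $S^{m-1}\times D^{m+1}$ by $D^m\times S^m$; for $m=1$ we require that it respect the orientation. Its {\bf core} is $D^m\times0$. The surgery is {\bf trivial} if its core is a small standard half disc in a chart where $M$ is linear.

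A {\bf real surgery} is a pair of conjugate surgeries along disjoint handles, which therefore miss the real locus. Two Milnor pairs are {\bf stably isotopic} if they become isotopic after a finite sequence of real surgeries on each.
\end{df}

For nonsingular $g$ set $E:=\C^n\setminus(M_g\cup\R^n)$. Let $S\subset E$ be a punctured tubular neighbourhood of $M_g\setminus F_g$, so that $S\simeq(M_g\setminus F_g)\times S^1$. The core of a surgery, with a collar removed, defines a map $(D^m,S^{m-1})\ra(E,S)$.

\begin{df}
We call $g$ {\bf taut} if $M_g\setminus F_g$ is connected and every map $(D^m,S^{m-1})\ra(E,S)$ is homotopic to a constant.
\end{df}

\begin{lem}\label{triv}
If $g$ is taut, the result of any $r$ real surgeries on $M_g$ is isotopic to the result of $r$ trivial ones, performed at any chosen nonreal points. Likewise, any surgery inside a standard ball pair is isotopic to a trivial one.
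\end{lem}

\Proof We work in the quotient by conjugation. By general position, the core of a surgery can be moved off the discs $0\times D^{m+1}$ of the earlier ones, and hence off their handles. So we may perform all the surgeries simultaneously.

In a general one parameter family, $m$-discs in a $(2m+2)$-manifold have no double points and no mutual intersections. The same holds for their boundaries in a $2m$-manifold. Hence homotopic systems of cores are isotopic.

Finally, the core determines the surgery. Indeed the handle is given by a subbundle of corank one in the normal bundle of the core, which has rank $m+2$, and this subbundle is prescribed along the boundary. It is unique up to homotopy because $\pi_m(S^{m+1})=0$; for $m=1$ the orientation selects one of the two possibilities.

For a standard ball pair the inclusion of the punctured tubular neighbourhood in the complement is a homotopy equivalence, so the same argument applies. \QED

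\section{Stable isotopy of Milnor pairs}

\begin{lem}\label{raise}
Let $g,g'\in\sP(a)$ be nonsingular, let $A>a_1$ be even, and let $\epsilon>0$ be sufficiently small. Let $G,G'\in\sP(A,a_2,\dots,a_n)$ be general and sufficiently close to $g+\epsilon x_1^A$ and $g'+\epsilon x_1^A$. If $M_G$ and $M_{G'}$ are stably isotopic, then so are $M_g$ and $M_{g'}$.
\end{lem}

\Proof Let $g_s$ be the segment from $g$ to $g'$. Choose $\rho$ so large that, for all $s$, the part of $M_{g_s}$ in $\{|x_1|\geq\rho\}$ contains no real point and no critical point of $x_1$. Let $G_s$ be a general path from $G$ to $G'$ close to $g_s+\epsilon x_1^A$. Choose $R>\rho$ large for the family $G_s$, and then a large ball $B'$ as in (F1). By (F2) everything is a product near $D_R\times\partial B'$, and this part of the boundary will play no role.

Since $\epsilon$ is small, $G$ and $G'$ cut out on $D_\rho\times B'$ the Milnor pairs of $g$ and $g'$, and every $M_{G_s}$ is transversal to $\{|x_1|=\rho\}$. On $D_R\times B'$ they cut out their own Milnor pairs. In the shell $\{\rho\leq|x_1|\leq R\}\times B'$ no $G_s$ has a real zero, and by (F3) none has a singular zero. So the parts of the $M_{G_s}$ in the shell form a trivial family. Compatibly with the identifications of the boundaries, we can therefore write
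$$M_G=M_g\cup C,\qquad M_{G'}=M_{g'}\cup C$$
with the same submanifold $C$ of the shell.

Write the shell as $\Sigma\times[\rho,R]$, where the second coordinate is $t=|x_1|$. The critical points of $t|_C$ are those of the holomorphic function $x_1$. They are nondegenerate of index $m$, and they come in conjugate pairs. For $\rho<\tau\leq R$ consider
$$C_\tau:=\{(\xi,u)\in\Sigma\times\R\ :\ \tau-u^2\geq\rho,\ (\xi,\tau-u^2)\in C\},$$
and rescale the range of $u$ to a fixed interval. This is the double of $C\cap\{t\leq\tau\}$. For $\tau$ close to $\rho$ it is a product. For $\tau=R$ it is $C\cup C^*$, where $C^*$ is the mirror image of $C$.

Near a critical point with critical value $c$ there are coordinates $(v,w,w_0)\in\R^m\times\R^m\times\R$ on $\Sigma$ in which
\begin{align*}
C&=\{w_0=0,\ t=c-|v|^2+|w|^2\},\\
C_\tau&=\{w_0=0,\ |w|^2+u^2-|v|^2=\tau-c\}.
\end{align*}
As $\tau$ passes $c$, the piece $S^{m-1}\times\R^{m+1}$ is replaced by $\R^m\times S^m$. This is a surgery, and it respects orientations since every $C_\tau$ is the double of an oriented manifold.

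After absorbing a collar, $M_g\cup C\cup C^*$ is therefore obtained from $M_g$ by real surgeries, and $M_{g'}\cup C\cup C^*$ is obtained from $M_{g'}$ in the same way. These two submanifolds are $M_G\cup C^*$ and $M_{G'}\cup C^*$, which are stably isotopic by hypothesis. \QED

We can now prove the precise form of Theorem B.

\begin{teo}\label{stable}
Let $g,g'\in\sP(a)$ be nonsingular, and assume that a compactly supported isotopy of $\R^n$ carries $F_g$ to $F_{g'}$. Then $M_g$ and $M_{g'}$ are stably isotopic.
\end{teo}

\Proof Transport $g|_{\R^n}$ by the isotopy, and then join the result linearly to $g'|_{\R^n}$, which has the same zeros and the same signs. We get a path of smooth functions on $\R^n$ which have $0$ as a regular value and are positive outside a fixed cube $Q=[-L,L]^n$.

Approximate finitely many closely spaced members of this path by polynomials, in the $C^1$ norm on $3Q$. Add $\sum(x_j/2L)^{2N}$ to each of them. For large $N$ this term is negligible on $Q$ and dominant outside $3Q$. Linear interpolation now gives a path of real polynomials $h_s$ from $g$ to $g'$, of bounded degree, which are positive outside $Q$ and have no real singular zero.

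Let $A$ be an even integer larger than all these degrees. Raise the exponents $a_1,\dots,a_n$ to $A$ one after the other, as in Lemma \ref{raise}. We arrive at nonsingular $G,G'\in\sP(A,\dots,A)$ which are positive outside $Q$ and as close to $g,g'$ on $Q$ as we wish. For small $\epsilon>0$ the path $h_s+\epsilon\sum x_j^A$, completed by two segments, joins $G$ to $G'$ in $\sP(A,\dots,A)$ without real singular zeros. By (F3) the Milnor pairs $M_G$ and $M_{G'}$ are isotopic. We conclude by applying Lemma \ref{raise} $n$ times. \QED

The surgeries in Theorem \ref{stable} may link the real locus. The next proposition allows us to exclude this without changing the real picture.

\begin{prop}\label{taut}
Let $g_0\in\sP(a)$ be general, with $F_{g_0}\neq\emptyset$. For large $\Lambda>0$ the polynomial
$$g(x):=g_0(x_1^3+\Lambda x_1,\,x')\in\sP(3a_1,a_2,\dots,a_n)$$
is nonsingular and taut.
\end{prop}

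\Proof Let $D$ be a disc containing the critical values of $x_1$ on $M_{g_0}$. For large $\Lambda$ the critical values of $x_1^3+\Lambda x_1$ lie outside $D$. Hence $M:=M_g$ is nonsingular, and the critical points of $x_1|_M$ are nondegenerate. Moreover one component $U$ of the preimage of $D$ lies near $i\sqrt\Lambda$, in the upper half plane. Over $U$ the pair $(\C^n,M)$ is diffeomorphic to $(\C^n,M_{g_0})$.

\smallskip
{\em The half spaces.} Let $M_\pm$ and $E_\pm$ be the parts of $M$ and of $\C^n\setminus M$ where $\pm\operatorname{Im}x_1>0$. They contain no real points. By (F2), $M_+$ and $E_+$ are obtained from their parts over $U$ by attaching cells of dimension $m$ and $m+1$ respectively. By Lemma \ref{conn}, $M_+$ is $(m-1)$-connected, $\pi_1(E_+)\cong\Z$ is generated by a meridian, and $\pi_i(E_+)=0$ for $2\leq i\leq m$. If $S_+\simeq M_+\times S^1$ is a punctured tubular neighbourhood of $M_+$, it follows that
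\begin{equation}\label{half}
(E_+,S_+)\ \text{is $m$-connected.}
\end{equation}
By conjugation the same holds in the lower half space.

\smallskip
{\em The wall.} We call $\{\operatorname{Im}x_1=0\}$ the wall, and write $F=F_g$. On each component of $F$ take a point where $x_1$ is minimal. Translate $x_1$ so that it vanishes there. By the Morse lemma there are local holomorphic coordinates $(x_1,z_1,\dots,z_m)$, real on $\R^n$, in which $M=\{x_1=\sum z_j^2\}$. For small $\delta>0$ and small real $c$ consider the sphere
$$\sigma_c:=\{x_1=c,\ z=is\ :\ s\in\R^m,\ |s|=\delta\},$$
which lies in the wall and misses $\R^n$. We have two observations.

(a) The sphere $\sigma_{-\delta^2}$ lies in $M$ and is a meridian of $F$ in $M$. It can be pushed into $M_+$. For $c\neq-\delta^2$ we have $\sigma_c\subset E$.

(b) For $c>0$, and also for $c<-\delta^2$, the sphere $\sigma_c$ is the equator of
$$\mu_c:=\{x_1=c+i\tau,\ z=is\ :\ \tau^2+|s|^2=\delta^2\}\subset E .$$
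This $m$-sphere is a meridian of $\R^n$ at the point $(c,0)$. The two ranges of $c$ give the two regions of $\R^n\setminus F$ adjacent to our component. Letting $c$ tend to $-\delta^2$ moves the equator, within the intersection of $E$ with the wall, into $S$.

\smallskip
{\em The case $m\geq2$.} The set $M\setminus F$ is connected. By general position and Lemma \ref{conn}, $\pi_{m-1}(M\setminus F)$ is generated (normally, if $m=2$) by meridians of $F$. By (a) they are trivial, since $M_+$ is $(m-1)$-connected. Hence $\pi_{m-1}(S)\ra\pi_{m-1}(E)$ is injective.

Similarly, $\pi_1(E)\cong\Z$, and $\pi_m(E)$ is generated as a module over $\pi_1(E)$ by the meridians of the regions of $\R^n\setminus F$. By (b) each such meridian is homotopic to a union of two discs, one in each half space, with common boundary in $S$. By \eqref{half} both discs can be deformed into $S$. So $\pi_m(S)\ra\pi_m(E)$ is onto, and $\pi_m(E,S)=0$.

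\smallskip
{\em The case $m=1$.} The connected surfaces $M_+$ and $M_-$ are joined through the nonreal points $\sigma_{-\delta^2}$, so $M\setminus F$ is connected. The intersection of $E$ with the wall is $\{x_1\in\R,\ x_2\notin\R\}$ with a real curve removed. It has two components, and by (b) both meet $S$. Given a path in $E$ with ends in $S$, make it transversal to the wall, and move each crossing point into $S$ within the wall. By \eqref{half} each of the resulting pieces can be deformed into $S$. \QED

\section{Trivial handles in Milnor fibres}

For $r\geq3$ prime to $3$ set
$$h_r:=x_1^3+x_2^{7r}+x_3^2+\dots+x_n^2 .$$
By the Milnor pair of $h_r$ we mean a Milnor ball together with a nonsingular nearby fibre. The boundary of this fibre is connected. No real structure is involved in the next lemma.

We shall use three known results.

\smallskip
(L) For $m\geq3$, two hypersurfaces of $S^{2m+1}$, each a $2m$-disc with $m$-handles attached, are isotopic if they have the same Seifert matrix (Levine \cite{le}, proof of Lemma 3).

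(FQ) A knot with Alexander polynomial one bounds a locally flat disc in $B^4$ whose complement has fundamental group $\Z$ (\cite{fq}, Theorem 11.7B).

(CP) Two locally flat oriented surfaces in $B^4$ of the same genus $\geq3$, bounded by the same knot with Alexander polynomial one and with complements of fundamental group $\Z$, are topologically isotopic relative to the boundary (Conway and Powell \cite{cp}).

\begin{lem}\label{absorb}
Let $(B,M)$ be the Milnor pair of $h_r$. There is a closed set $M^-\subset B$, equal to $M$ in a collar of $\partial B$, such that $M$ is isotopic to the result of $r$ trivial surgeries on $M^-$ performed in this collar. For $n\geq4$, both $M^-$ and the isotopy are smooth. For $n=2,3$ the isotopy is topological.
\end{lem}

\Proof The Milnor fibre is a Seifert hypersurface $V\subset\partial B$ pushed into the ball \cite{mi}. By the Thom--Sebastiani formula \cite{sa}, its Seifert form is, up to sign, the form on $\Z^{7r-1}\oplus\Z^{7r-1}$ given by
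$$\theta((u;w),(u';w'))=\beta(u,u')-\beta(u,w')+\beta(w,w'),$$
where $\beta(u,u')=\sum u_i(u'_i-u'_{i+1})$. Take
$$u=(0,1,2,2,1,0,\dots,0),\qquad w=(1,2,2,1,0,0,\dots,0),$$
and put $\alpha=(u;w)$, $\gamma=-\alpha-(e_6;0)$. Then $\beta(u,u)=\beta(w,w)=2$, $\beta(u,w)=4$ and $\beta(u,e_6)=-1$, while $\beta(e_6,u)=\beta(e_6,w)=0$. It follows that
$$\theta(\alpha,\alpha)=\theta(\gamma,\gamma)=\theta(\gamma,\alpha)=0,\qquad\theta(\alpha,\gamma)=1 .$$
Shifting the indices by multiples of $7$ gives $r$ such pairs, orthogonal to each other for $\theta$. On their span $\theta$ is the Seifert form of a flat disc with $r$ trivial surgeries.

For $m\neq2$ this span is the middle homology of a submanifold $T\subset V$ which is a disc with $2r$ handles of index $m$ and has connected boundary. For $m\geq3$ this follows from the Whitney trick. For $m=1$ it holds because $\partial V$ is connected, so that every symplectic basis of $H_1(V)$ is geometric. Pushing $T$ deeper than the rest of $V$, we may assume that $M$ meets a smaller concentric ball $B_1$ in a pushed-in copy of $T$.

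\smallskip
{\em The case $m\geq3$.} By (L), $T$ is isotopic to a flat disc with $r$ trivial surgeries. We obtain $M^-$ by putting this disc in place of $T$, and we slide the surgeries into the collar.

\smallskip
{\em The case $m=1$.} The knot $\partial T$ has Alexander polynomial one. Let $\Delta\subset B_1$ be a disc as in (FQ), chosen to be a product near $\partial B_1$. Perform $r$ trivial surgeries in this product part. The resulting surface has complement with fundamental group $\Z$, as does every pushed-in Seifert surface. By (CP) it is topologically isotopic to $T$. We obtain $M^-$ by putting $\Delta$ in place of $T$, and again slide the surgeries into the collar.

\smallskip
{\em The case $m=2$.} We suspend the previous case. Let $\{h=0\}\subset B^4$ be the Milnor curve. Let $\Gamma^-$ be the surface just constructed, $\Gamma^+$ the result of the $r$ surgeries, and $\phi$ the end of an isotopy carrying the curve to $\Gamma^+$. For a continuous function $\kappa$ equal to $h$ near $\partial B^4$ put
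$$M(\kappa):=\{\kappa+x_3^2=0\}\subset B^4\times D,$$
where $D$ is a large disc. Then $M=M(h)$, and $\phi\times\mathrm{id}$ carries it to $M(h\circ\phi^{-1})$.

By Alexander duality there is a function $\kappa^-$ with zero set $\Gamma^-$ which equals $h$ in the collar. Put $M^-:=M(\kappa^-)$. Each surgery on $\Gamma^-$ is produced by deforming $\kappa^-$ in a small ball through the local model $(v_1^2+v_2^2-v_3^2-\tau)+iv_4$. Let $\kappa^+$ be the resulting function, with zero set $\Gamma^+$. Adding $x_3^2$ adds one positive and one negative square to the real part of the model. So $M(\kappa^+)$ is obtained from $M^-$ by $r$ surgeries. Each lies in a standard ball pair, and is trivial by Lemma \ref{triv}.

It remains to compare $\kappa_0:=h\circ\phi^{-1}$ with $\kappa_1:=\kappa^+$. The group $H_1(B^4\setminus\Gamma^+)$ is generated by a meridian near $\partial B^4$. Hence $\kappa_1=e^\lambda\kappa_0$ off $\Gamma^+$, where $\lambda$ is continuous and vanishes near $\partial B^4$. Put $\kappa_t=e^{t\lambda}\kappa_0$, so that $|\kappa_t|\leq\max(|\kappa_0|,|\kappa_1|)$. Let $\chi$ be a smooth function supported in $[1/2,2]$ with $\chi(1)=1$. Over each point outside $\Gamma^+$, the flow of
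$$\dot x_3=\tfrac12\,\lambda\,\chi(|x_3|^2/|\kappa_t|)\,x_3$$
carries the roots of $\kappa_0+x_3^2$ to those of $\kappa_t+x_3^2$. Its support shrinks to the origin as the point approaches $\Gamma^+$. So it extends by the identity to a topological isotopy of $B^4\times D$, which carries $M(\kappa_0)$ to $M(\kappa_1)$. \QED

\begin{prop}\label{replace}
Let $g,g'\in\sP(a)$ be nonsingular and taut, with $F_g$ isotopic to $F_{g'}$. For all large $r$ prime to $3$ the following holds.

Let $Y\subset\C\PP^n$ be a nonsingular real hypersurface which meets an invariant ball $B$ in the Milnor pair of $g$. Suppose that it meets another ball $B_z$ in the Milnor pair of $h_r$, where $B$, $B_z$ and the conjugate of $B_z$ are disjoint. Then $Y$ is equivariantly isotopic to the submanifold $Y'$ obtained by replacing $M_g$ with $M_{g'}$. The isotopy is smooth for $n\geq4$ and topological for $n=2,3$.
\end{prop}

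\Proof By Theorem \ref{stable} and Lemma \ref{triv}, $M_g$ and $M_{g'}$ become isotopic after trivial real surgeries. Their Euler characteristics agree, so the number $r$ of surgeries is the same on both sides. Adding further trivial surgeries near the boundary, we may take $r$ to be any large number.

Apply Lemma \ref{absorb} in $B_z$, and its conjugate in the conjugate ball. Then $Y$ is isotopic to a set $Y^-$ with $r$ trivial real surgeries. Likewise $Y'$ is isotopic to $Y'^-$ with the same surgeries, where $Y^-$ and $Y'^-$ differ only in $B$.

The set $Y\setminus\R\PP^n$ is connected or has two conjugate components, and $Y\cap\partial B_z$ is connected. So we can slide the surgeries into $B$ along a path of nonreal points in the smooth part of $Y^-$. After this the two sets agree outside $B$, and inside $B$ they are isotopic by the first paragraph. \QED

\section{Hypersurfaces with a deep nest}

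We now write the affine coordinates as $(x,y)$, with $x=(x_1,\dots,x_m)$.

\subsection*{The local models}
Fix $k$, and let $1\leq j\leq k$. Choose $2k$ disjoint closed balls in $\R^m$, with centres $\xi_l$ and radius $\delta$. Take $j$ of them in $\{|x|<1\}$ and the others in $\{2<|x|<3\}$. The polynomial
$$v(x)=-\eta\,(|x|^2-1)(|x|^2-4)\prod_l(|x-\xi_l|^2-\delta^2)$$
is nonnegative exactly on these balls and on the shell $\{1\leq|x|\leq2\}$. We take $\eta>0$ so small that $v<1$. Choose a real polynomial $c(x)$ with $|c|<1$ on the shell and $|c-20|<1$ on the balls, and consider
\begin{equation}\label{model}
(|x|^2+y^2-100)\big((y-c(x))^2-v(x)\big).
\end{equation}
This polynomial is monic of degree four in $y$, and positive outside a compact subset of $\R^n$. Its real zero set is regular, and consists of:

\begin{itemize}
\item a sphere $O$ of radius $10$;
\item inside $O$, the boundary of a region $\Theta\cong S^{m-1}\times D^2$ lying over the shell (for $m=1$ this is a pair of discs);
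\item outside $O$, the boundaries of $2k$ balls $K_l$ lying over the chosen balls.
\end{itemize}
Up to isotopy of $\R^n$ this set does not depend on $j$, since the $K_l$ can be moved freely outside $O$.

Add $\epsilon\sum x_i^b$ to \eqref{model}, with $b$ large and even and $\epsilon>0$ small. Perturb the lower order terms generically, and substitute $x_1^3+\Lambda x_1$ for $x_1$. We use the same $b,\epsilon,\Lambda$ for all $j$. The substitution is a diffeomorphism of $\R^m$, so it does not affect the above description of the projection to $\R^m$. By Proposition \ref{taut} we obtain nonsingular taut polynomials
$$g_1,\dots,g_k\in\sP(3b,b,\dots,b,4)$$
with isotopic real parts and with a common leading part $y^4+f(x)$. Let $\sK$ be their convex hull. Fix $r$ so that Proposition \ref{replace} applies to all the pairs $(g_1,g_j)$.

\subsection*{The hypersurfaces}
Let first $d=2e+4$ be even and large. On $\PP^n$ use coordinates $(x_0:\dots:x_m:y)$, and put
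$$q=x_0^2+\dots+x_m^2,\qquad o=(0:\dots:0:1),\qquad p=(1:0:\dots:0).$$
For a monomial $\mu$ in $x_1,\dots,x_m,y$ of degree at most $3b$, let $\mu^\sharp=\mu\,x_0^{\iota}q^l$ be the form of degree $d$ with $\iota\in\{0,1\}$. Extend $\sharp$ linearly. For small $\lambda>0$ consider
$$P_0:=y^4\prod_{i=1}^e(q-\lambda y^2/i)+f^\sharp .$$
Rescaling $y$ turns $f^\sharp$ into a small perturbation of the first term. The product is positive on the real points of $\{y=0\}$, and $f^\sharp$ is positive there except at $p$. Hence the real zero set of $P_0$ consists of the point $p$ and of $e$ regular nested spheres around $o$. We call these spheres the {\bf nest}.

For $g\in\sK$, let $\ell_t$ be obtained from $g-y^4-f$ by multiplying each monomial of weight $w$ by $t^{1-w}$. Put
$$P_g:=P_0+\ell_t^\sharp ,\qquad t>0\ \text{small},$$
as in Viro's patchworking \cite{vi}. In the chart $x_0=1$, let $B$ be a large weighted ball contracted by the weighted dilation of ratio $t$. After undoing this dilation, $P_g/t$ tends to $g$ on the ball as $t\ra0$. At real points near $p$ and outside $B$, the term $\ell_t^\sharp$ is dominated by $P_0>0$. Away from $p$ we have $P_g\ra P_0$. Thus for small $t$, uniformly in $g\in\sK$:

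\begin{itemize}
\item $P_g$ is as close as we wish to $g$ on $B$, after rescaling;
\item the real zero set of $P_g$ outside $B$ is regular and is a nest of depth $e$.
\end{itemize}

For odd $d=2e+5$ we multiply all these forms by $x_0-y$. This adds a real hyperplane, disjoint from $B$ and from the nest.

Choose a point $z$ with $y=q=0$; it is not real. Every $P_g$ vanishes at $z$ to order at least $d/2-3b$, which exceeds $7r$ for large $d$. For large $d$ there is also a real form of degree $d$ whose $7r$-jet at $z$, in some local coordinates, is $h_r$. Let $P'$ be a small multiple of this form plus a far smaller general real form, and set
$$Y_j:=\{P_{g_j}+P'=0\},\qquad j=1,\dots,k .$$
These are nonsingular real hypersurfaces of degree $d$. Each $Y_j$ meets $B$ in the Milnor pair of $g_j$, and meets a small ball around $z$ in the Milnor pair of $h_r$.

\begin{prop}\label{iso}
The $Y_j$ are equivariantly isotopic, smoothly for $n\geq4$ and topologically for $n=2,3$.
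\end{prop}

\Proof Join $Y_1$ to $Y_j$ by the path $P_g+P'$, where $g$ runs over the segment from $g_1$ to $g_j$, and perturb the path generically. Its members are transversal to $\partial B$ and have no real singular point outside $B$. By (F3) they have no nonreal singular point. So $Y_j$ is equivariantly isotopic to the submanifold obtained from $Y_1$ by replacing $M_{g_1}$ with $M_{g_j}$. Now apply Proposition \ref{replace}. \QED

\begin{prop}\label{rigid}
No two of the $Y_j$ are rigidly isotopic, even after a real projective transformation.
\end{prop}

\Proof Let $Y$ be any nonsingular real hypersurface of degree $d$ such that the pair $(\R\PP^n,Y\cap\R\PP^n)$ is diffeomorphic to that of $Y_1$. Since $e\geq3$, the topology of this pair singles out the nest, the sphere $O$, the region $\Theta$ and the set of the $2k$ balls $K_l$. Choose a point $o$ inside the innermost sphere of the nest, and let $\pi$ be the projection from $o$ to $\R\PP^{m}$.

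We claim that
\begin{equation}\label{bez}
\pi(\Theta)\cap\pi(K_l)=\emptyset\quad\text{for all } l .
\end{equation}
A real line is not contained in a ball. So a line through $o$ meets each sphere of the nest at least twice, and for odd $d$ it also meets the one-sided component. This accounts for $d-4$ intersections with $Y$. If the line met both $\Theta$ and $K_l$, it would meet each of $O$, $\partial\Theta$ and $\partial K_l$ at least twice, counting multiplicities. The total would be at least $d+2$. As the line is not contained in $Y$, this contradicts B\'ezout's theorem.

Let $\zeta$ be the mod $2$ cycle given by the core $S^{m-1}\times0$ of $\Theta$. It lies in a ball not containing $o$, so $\pi(\zeta)$ is null-homologous in $\R\PP^m$. Choose points $\kappa_l\in K_l$. Call $K_l$ and $K_{l'}$ equivalent if a general path from $\pi(\kappa_l)$ to $\pi(\kappa_{l'})$ meets $\pi(\zeta)$ an even number of times.

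By \eqref{bez}, this relation does not depend on the choices of $o$, $\kappa_l$ and $\zeta$, and it is constant along a rigid isotopy. It is also preserved by real projective transformations. For $Y_j$ the projection is $(x,y)\mapsto x$, and the two equivalence classes have $j$ and $2k-j$ elements. These unordered pairs are distinct for $j=1,\dots,k$. \QED

Propositions \ref{iso} and \ref{rigid} together prove Theorem A. We end with its application to abstract real manifolds.

\medskip
{\it Proof of Theorem C.} Take $n\geq4$ and $d$ large and even. Let $Z_j$ be the double covering $w^2=P_{g_j}+P'$ of $\PP^n$, with its natural real structure. These manifolds are simply connected, have $b_2=1$ and ample canonical class, and lie in one connected complex family.

The isotopies of Proposition \ref{iso} lift to diffeomorphisms of the $Z_j$, after being made linear in the direction normal to the branch locus. They preserve the innermost ball of the nest, where all the defining forms have the same sign. So the lifts commute with the real structures as well as with the covering involutions.

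Consider an equivariant deformation of the action of $(\Z/2)^2$ over a disc. Dividing by the holomorphic involution gives a smooth family with one fibre $\PP^n$. By Siu's theorem \cite{si}, every fibre is $\PP^n$. Over the real interval the branch loci then form a rigid isotopy, up to real projective transformations. By Proposition \ref{rigid}, no chain of such deformations joins two different $Z_j$.

Now consider a real family of K\"ahler manifolds over a disc, one of whose fibres is a double covering $Z$ of this kind. Since $b_2=1$ and $c_1\neq0$, on each fibre either $K$ or $-K$ is ample. By connectedness $K$ is ample on all fibres.

The anti-invariant part of $H^1(Z,T_Z)$ is $H^1(\PP^n,T_{\PP^n}(-d/2))=0$. Hence the covering involution extends to the nearby fibres. The relative automorphism group of a canonically polarized family is finite and unramified over the base \cite{mm}, so the involution extends over the whole disc. As above, all the quotients are $\PP^n$. On each fibre the involution is the covering involution of the map given by the ample generator of the Picard group. It therefore commutes with the real structure, and we are in the previous case. \QED

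\begin{oss}\label{low}
For $n=2,3$ the proof shows that the $Y_j$ become smoothly equivariantly isotopic after $r$ trivial real surgeries. Lemma \ref{absorb} is the only step that leaves the smooth category, and our argument does not decide whether this is necessary. Thus, for each pair of our plane curves, one of two things happens. Either the two curves are smoothly equivariantly isotopic without being rigidly isotopic, or they are equivariantly isotopic by homeomorphisms but not by diffeomorphisms.
\end{oss}

\end{document}
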